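\documentclass[11pt,reqno,a4paper]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\def\eps{\varepsilon}
\def\e{{\rm e}}
\def\dd{{\rm d}}
\def\ddt{\frac{\dd}{\dd t}}
\def\T{\mathbb{T}}
\def\de{\partial}
\def\l{\langle}
\def\r{\rangle}
\def\EE{\mathcal{E}}
\def\RR{\mathcal{R}}
\def\DD{\mathcal{D}}
\def\NN{\mathcal{N}}
\def\XX{\mathcal{X}}
\def\HH{\mathcal{H}}
\def\ee{\mathfrak{e}}
\def\PP{\mathfrak{P}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title{The Heyvaerts--Priest law for nonlinear Alfv\'en waves}
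\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the two-dimensional incompressible MHD equations, with small and comparable viscosity $\nu$ and resistivity $\eta$, near a periodic sheared magnetic field $(b(y),0)$ without zeros. We prove that finite-energy perturbations of size $o(\nu^{1/3})$ split into two Alfv\'en waves, whose $k$-th modes are damped by the factor $\exp(-(\nu+\eta)k^2b'(y)^2t^3/6)$ predicted by Heyvaerts and Priest in 1983. The data need no regularity or symmetry. The exponent $1/3$ is optimal for linear behavior: at amplitude $\nu^{1/3}$ we find a nonlinear phase shift. We also show that waves of any small amplitude, unrelated to $\nu$, are dissipated faster than by diffusion.

The proof combines an exact nonlinear energy with oscillating test functions that depend on the magnetic flux instead of $y$. Such functions do not see the nonlinear transport across the field lines, where the large gradients are.
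\end{abstract}

\maketitle

\section{Introduction}
Alfv\'en waves on neighboring lines of a non-uniform magnetic field travel at different speeds and drift out of phase. In 1983, Heyvaerts and Priest \cite{HP83} proposed that the resulting gradients let a very weak dissipation heat the solar corona. We study this mechanism for the equations of magnetohydrodynamics (MHD)
\begin{equation}\label{eq:MHD}
\begin{cases}
\de_tU+U\cdot\nabla U+\nabla\Pi=B\cdot\nabla B+\nu\Delta U,\\
\de_tB+U\cdot\nabla B=B\cdot\nabla U+\eta\Delta B,\\
\dv U=\dv B=0,
\end{cases}
\qquad (x,y)\in\T^2,
\end{equation}
where $\T=\mathbb{R}/2\pi\mathbb{Z}$. They have the exact solutions $U=0$, $B=b(t,y)e_1$, with $b(t)=\e^{\eta t\de_{yy}}b_0$.

A simple model shows what to expect. Set $\mu=(\nu+\eta)/2$, and discard the pressure, the nonlinearity and the coupling between the two directions of propagation. Each wave then obeys
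\begin{equation}\label{eq:model}
\de_tw^\pm\mp b\,\de_xw^\pm=\mu\Delta w^\pm .
\end{equation}
If $b$ is an affine function of $y$, this equation is solved by
\begin{equation}\label{eq:HP}
w^\pm=\exp\Big\{ik(x\pm b(y)t)-\mu k^2t-\frac{\nu+\eta}{6}k^2(b')^2t^3\Big\}.
\end{equation}
The last term is the \emph{Heyvaerts--Priest law}. It replaces the diffusive time $\mu^{-1}$ by $\mu^{-1/3}$.

None of the discarded terms is obviously negligible. The pressure couples all field lines with a strength of order one. A wave of amplitude $\eps$ develops a gradient of size $\eps t$, whose integral up to time $\mu^{-1/3}$ is small only if $\eps\ll\mu^{2/3}$. To our knowledge, it has remained open whether the law holds for the nonlinear system \eqref{eq:MHD}, and up to which amplitude the waves behave linearly. We answer both questions.

\subsection{The main results}
We assume that, for a fixed $\PP\geq1$,
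\begin{equation}\tag{H}\label{eq:H}
b_0\in C^\infty(\T),\qquad b_0>0,\qquad b_0'\text{ has finitely many zeros},\qquad \PP^{-1}\leq\nu/\eta\leq\PP,
\end{equation}
and we write
\[
U=\eps u,\qquad B=b(t,y)e_1+\eps a .
\]
Let $\XX$ be the space of pairs $(u,a)$ of real, divergence-free $L^2$ vector fields with zero integral. Each datum in $\XX$ generates a unique global solution, which is continuous in $L^2$ and smooth for $t>0$ \cite{ST83}. The subscript $\neq$ denotes a function minus its $x$-average.

The initial amplitudes of the two waves are determined by the ideal linearized system
\begin{equation}\label{eq:lin}
\de_tu+\nabla\Pi=b_0\de_xa+b_0'a_2e_1,\qquad \de_ta=b_0\de_xu-b_0'u_2e_1 .
\end{equation}
Given $(u^{in},a^{in})\in\XX$, let $m^\pm(y)$ be the $x$-average of $(u_1^{in}\pm a_1^{in})/2$. We show in Proposition \ref{prop:scat} that there are unique $F^\pm=\sum_{k\neq0}F_k^\pm(y)\e^{ikx}\in L^2(\T^2)$ such that the solution of \eqref{eq:lin} satisfies
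\begin{equation}\label{eq:scat}
\lim_{t\to\infty}\Big\|\frac{u\pm a}{2}(t)-\big(m^\pm(y)+F^\pm(x\pm b_0(y)t,y)\big)e_1\Big\|_{L^2}=0 .
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:H}. Consider a sequence of solutions of \eqref{eq:MHD} along which
\[
\mu\to0,\qquad \eps\mu^{-1/3}\to\lambda\in[0,\infty),\qquad (u,a)(0)\to(u^{in},a^{in})\ \text{ in }\XX .
\]
If $\lambda>0$, assume also that $\de_xF^\pm\in L^\infty$. Then, for every sequence of times $t\to\infty$ with $\mu^{1/3}t\to\tau\in[0,\infty)$,
\begin{equation}\label{eq:main}
\Big\|\frac{u\pm a}{2}(t)-W^\pm(t)e_1\Big\|_{L^2}\to0,
\end{equation}
where
\[
W^\pm=m^\pm(y)+\sum_{k\neq0}F^\pm_k(y)\exp\Big\{ik\big(x\pm b_0(y)t-2\lambda\tau\,m^\mp(y)\big)-\frac{\nu+\eta}{6}k^2b_0'(y)^2t^3\Big\}.
\]
In particular, the wave energy obeys the law
\begin{equation}\label{eq:law}
\|(u,a)_{\neq}(t)\|_{L^2}^2\to4\pi\sum_{\pm}\sum_{k\neq0}\int_\T|F_k^\pm(y)|^2\,\e^{-\frac23k^2b_0'(y)^2\tau^3}\dd y .
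\end{equation}
\end{theorem}

This yields a threshold statement that is uniform on Sobolev balls and global in time.

\begin{corollary}\label{cor:thr}
Assume \eqref{eq:H} and let $\alpha,\delta>0$. There exist $c,K>0$ with the following property. If $\mu\leq c$, if the initial perturbation has zero $x$-average, and if
\[
\eps:=\|(U,B-b_0e_1)(0)\|_{H^\alpha}\leq c\,\mu^{1/3},
\]
then $\|(U,B-be_1)(t)\|_{L^2}\leq\delta\eps$ for all $t\geq K\mu^{-1/3}$.
\end{corollary}

A weaker form of enhanced dissipation holds with no relation between $\eps$ and $\mu$.

\begin{theorem}\label{thm:all}
Assume \eqref{eq:H} and let $\delta>0$. There exists $c>0$ such that, whenever $\eps\leq c$, $\mu\leq c$ and $\|(u,a)(0)\|_{L^2}\leq1$,
\[
\mu\int_0^{1/\mu}\|(u,a)_{\neq}(t)\|_{L^2}^2\,\dd t\leq\delta .
\]
\end{theorem}

\begin{remark}[On the exponent $1/3$]
For $\lambda=0$, the function $W^\pm$ is linear in the datum and does not depend on $\eps$. This fails for every $\lambda>0$. Indeed, Proposition \ref{prop:scat} provides a datum with $F^+=\cos x$, $F^-=0$ and $m^\pm=\frac12\sin y$. Its modes $k=\pm1$ acquire the factor $\e^{-ik\lambda\tau\sin y}$. Hence $\mu^{1/3}$ is exactly the amplitude at which the linear description breaks down. The phase does not affect \eqref{eq:law}, and we do not know whether the energy law alone persists at larger amplitudes.
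\end{remark}

\begin{remark}[On the assumptions]
Every positive, non-constant, analytic profile is allowed, however large its shear. For $\lambda=0$ the datum is an arbitrary element of $\XX$. The extra condition for $\lambda>0$ holds on a dense subspace of $\XX$, again by Proposition \ref{prop:scat}. The waves of \cite{HP83} are polarized along an ignorable direction and satisfy a closed linear equation. Ours are polarized in the plane, so they feel the pressure and interact with each other.
\end{remark}

\begin{remark}[On rates]
The limit \eqref{eq:law} tends to zero as $\tau\to\infty$. It need not do so exponentially, because $b_0'$ has zeros. We obtain no rate of convergence in \eqref{eq:main}, and the constants $c,K$ come from compactness arguments.
\end{remark}

\subsection{Phase mixing and enhanced dissipation}
For the scalar equation \eqref{eq:model}, sharp decay rates follow from hypocoercivity \cite{BCZ17}, and a commuting vector field gives mixing estimates that are uniform in $\mu$ \cite{CZ20}. For the ideal linearized MHD equations, damping by phase mixing was proved by Ren and Zhao \cite{RZ17} for positive monotone fields in a channel. Non-monotone profiles and background flows were treated by Liu, Masmoudi, Zhai and Zhao \cite{LMZZ22}. At fixed viscosity and zero resistivity, Cai, Han and Zhao \cite{CHZ26} proved nonlinear stability of non-vanishing sheared fields under symmetry assumptions.

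The closest work is that of Masmoudi and Zhao \cite{MZ26}, on the field $(y,0)$ in $\T\times\mathbb{R}$ with $\nu=\eta$. That field has a neutral line, which produces a slow mode with decay rate $\nu^{2/3}$. They prove exponential decay for perturbations of size $\nu^{3/4}$ with Sobolev regularity in $x$, and of size $\nu^{2/3}$ with Gevrey regularity in $x$, and they show that $2/3$ is sharp. Our results concern the complementary case of fields without a neutral line, where the admissible amplitude turns out to be much larger. The exponent $1/3$ is the one known for Sobolev perturbations of the Couette flow in the Navier--Stokes equations \cite{MZ22}. For MHD near the Couette flow, where mixing is caused by the velocity, see \cite{Dolce,WZ24}.

\subsection{Main ideas}
We label each field line by the height $s$ at which the background carries the same flux, and we measure the magnetic perturbation by $\eps h=B-b(t,s)e_1$. The quantity $\|u\|^2+\|h\|^2$ is an exact invariant of nonlinear ideal MHD. It is an energy--Casimir functional in the sense of \cite{HMRW85}, and $h$ is a nonlinear version of the good unknown used for MHD boundary layers in \cite{LXY19}. This energy and its dissipation are the only bounds on the solution that we use.

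We then compare $(u,h)$ with the waves \eqref{eq:HP} by the relative energy method \cite{Daf79}, with $s$ in place of $y$. The label $s$ is constant along $B$ and is transported by $U$, up to resistivity. As a result, the quadratic terms fall only on $x$-derivatives of the waves and have size $\eps$ instead of $\eps t$. The waves remain bounded under the vector fields
\[
J_\pm=\de_s\mp tb_0'(s)\de_x,\qquad [J_\pm,\de_t\mp b_0(s)\de_x]=0 .
\]
As in \cite{CZ20}, this converts an antiderivative in $s$ into a factor $1/t$. We use that gain to make the test velocity divergence-free, which removes the pressure. Non-resonant interactions are averaged out as in \cite{Sch94}.

The initial layer is handled by scattering theory, with a conjugate operator of the type used for shear flows in \cite{GNRS20}. Theorem \ref{thm:all} follows the compactness scheme of \cite{CKRZ08,LX19}.

\subsection{Notation and conventions}
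We write $\|\cdot\|$ and $\l\cdot,\cdot\r$ for the norm and scalar product of $L^2$. We set $\nabla^\perp=(\de_y,-\de_x)$ and $\curl f=\de_yf_1-\de_xf_2$, so that $\l f,\nabla^\perp\phi\r=-\l\curl f,\phi\r$. A bar denotes the $x$-average, and
\[
\ell=\mu^{1/3},\qquad \kappa=\frac{\nu-\eta}{\nu+\eta},\qquad D_t=\de_t+\eps u\cdot\nabla,\qquad \omega=\curl u .
\]
Limits are taken along sequences of solutions, whose index is omitted. Implicit constants never depend on $\eps,\nu,\eta$ or $t$.

\section{Energy estimates in flux coordinates}
Write $a=\nabla^\perp\psi$ with $\int\psi=0$. Let $\Psi_b(t,y)$ be the primitive of $b$ in $y$ that is a linear function plus a periodic function of zero mean. The flux $\Psi=\Psi_b+\eps\psi$ satisfies $B=\nabla^\perp\Psi$ and
\[
D_t\Psi=\eta\Delta\Psi .
\]
No function of time appears on the right, because $\bar u_2=0$ and all terms therefore have zero mean.

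Since $b\geq\min b_0>0$, we may define $s=y+\eps\sigma$, with $\sigma$ periodic, by
\[
\Psi_b(t,s(t,x,y))=\Psi(t,x,y).
\]
Let $\beta,\beta',\beta''$ denote $b,\de_yb,\de_{yy}b$ evaluated at $(t,s)$, and put
\[
h=\beta\nabla^\perp\sigma,\qquad j=\curl h+\frac{\beta'}{\beta}h_1,\qquad \EE=\frac12\big(\|u\|^2+\|h\|^2\big).
\]

\begin{proposition}\label{prop:energy}
For every $\eps>0$ and $t>0$,
\begin{equation}\label{eq:energy}
\ddt\EE+\nu\|\omega\|^2+\eta\|j\|^2=\eta\int\frac{\beta''}{\beta}|h|^2 .
\end{equation}
Moreover $\|\sigma\|\lesssim\|h\|\lesssim\|a\|\lesssim\|h\|$ and $\|\nabla a\|\lesssim\|\nabla h\|+\|h\|$, and
\begin{equation}\label{eq:apriori}
\EE(t)\lesssim\EE(t_0)\quad\text{for }t\geq t_0\geq0,\qquad \mu\int_0^{1/\mu}\|\nabla(u,h)\|^2\dd t\lesssim\EE(0).
\end{equation}
The constants depend only on $b_0$ and $\PP$.
\end{proposition}

\subsection{Energy balance and proof of Proposition \ref{prop:energy}}
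The definitions give
\begin{equation}\label{eq:geom}
B=\beta\nabla^\perp s=\beta e_1+\eps h,\qquad \curl B=\beta'+\eps j,\qquad \dv h=\frac{\beta'}{\beta}h_2 .
\end{equation}
In particular $B\cdot\nabla s=0$. The equation for $\Psi$ and the identity $\de_t\Psi_b=\eta\de_yb$ give
\begin{equation}\label{eq:s}
D_ts=\eps\eta\,j/\beta .
\end{equation}
We insert into \eqref{eq:MHD} the relations
\[
B\cdot\nabla B=\eps B\cdot\nabla h,\qquad D_t\beta=\eta\beta''+\eps\eta\frac{\beta'}{\beta}j,\qquad \Delta B=\beta''\Big(e_1+\frac{\eps h}{\beta}\Big)+\eps\nabla^\perp j .
\]
After rescaling the pressure, we obtain
\begin{align}
D_tu+\nabla\Pi&=B\cdot\nabla h+\nu\Delta u,\qquad\qquad D_t\omega=B\cdot\nabla j+\nu\Delta\omega,\label{eq:u}\\
D_th&=B\cdot\nabla u+\eta\Big(\nabla^\perp j-\frac{\beta'}{\beta}je_1+\frac{\beta''}{\beta}h\Big).\label{eq:h}
\end{align}
Testing with $u$ and $h$ proves \eqref{eq:energy}, since $\l h,\nabla^\perp j\r-\l h_1,\beta'j/\beta\r=-\|j\|^2$. We have $|\beta''/\beta|\lesssim\e^{-\eta t}$, and $\|\nabla h\|\lesssim\|j\|+\|h\|$ by \eqref{eq:geom}. Gronwall's lemma therefore gives \eqref{eq:apriori}.

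To compare $a$ and $h$, observe that
\begin{equation}\label{eq:ah}
\psi=\sigma\int_0^1b(t,y+\eps\xi\sigma)\,\dd\xi,\qquad a-h=\frac{\beta-b(t,y)}{\eps}e_1=\sigma\int_0^1\de_yb(t,y+\eps\xi\sigma)\,\dd\xi\ e_1 .
\end{equation}
The first relation gives $\|\sigma\|\lesssim\|\psi\|\lesssim\|a\|$. Since $\int\psi=0$, it also shows that $\sigma$ has zero mean for a weight bounded above and below, so $\|\sigma\|\lesssim\|\nabla\sigma\|\lesssim\|h\|$. The second relation then gives the equivalence of $\|a\|$ and $\|h\|$. Differentiating its middle expression gives $\|\nabla(a-h)\|\lesssim\|\sigma\|_{H^1}$. This completes the proof.

\subsection{Bounded time intervals}
Suppose that $\eps\to0$, that $b(t)\to b_*$ in $C^1$, and that $\psi\to\psi_*$ in $L^2$. Then $\eps\sigma\to0$ in measure, and \eqref{eq:ah} implies
\begin{equation}\label{eq:limah}
\sigma\to\psi_*/b_*,\qquad a-h\to(b_*'\psi_*/b_*)\,e_1\qquad\text{in }L^2 .
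\end{equation}
Accordingly, for solutions of \eqref{eq:lin} we define $\sigma=\psi/b_0$ and $h=a-b_0'\sigma e_1=b_0\nabla^\perp\sigma$. In these variables \eqref{eq:lin} reads
\begin{equation}\label{eq:linh}
\de_tu+\nabla\Pi=b_0\de_xh,\qquad \de_th=b_0\de_xu,\qquad \dv u=\dv(h/b_0)=0,
\end{equation}
and it conserves $\|u\|^2+\|h\|^2$.

\begin{lemma}\label{lem:short}
Let $\eps,\mu\to0$, with data bounded in $\XX$. Let $t_0\geq0$ vary so that $\eta t_0\to\rho<\infty$ and $(u,a)(t_0)$ converges weakly. Then, for each fixed $t\geq0$, $(u,a)(t_0+t)$ converges weakly to the corresponding solution of \eqref{eq:lin}, with $b_0$ replaced by $\e^{\rho\de_{yy}}b_0$. If $t_0=0$ and the data converge strongly, then $(u,h)(t)$ converges strongly to the solution of \eqref{eq:linh}.
\end{lemma}

\begin{proof}
The pair $(u,a)$ is bounded in $L^\infty_tL^2$. It solves \eqref{eq:lin} with profile $b(t)$, up to diffusion terms and divergences of quadratic terms multiplied by $\eps$. These errors tend to zero in $L^\infty_tH^{-3}$. By the Arzel\`a--Ascoli theorem, subsequences converge weakly at every time to solutions of the limiting system. Such solutions are unique, because each Fourier mode in $x$ solves a linear equation with a bounded generator.

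In the last case, \eqref{eq:limah} shows that $(u,h)(0)$ converges strongly and $(u,h)(t)$ converges weakly. By \eqref{eq:energy}, $\limsup\EE(t)\leq\lim\EE(0)$. The right-hand side is the energy of the weak limit, so the convergence is strong.
\end{proof}

\section{Scattering for the ideal linearized problem}
From now on we use the Els\"asser variables
\[
w^\pm=\tfrac12(u\pm h),\qquad \EE=\|w^+\|^2+\|w^-\|^2 .
\]
For \eqref{eq:linh} the $x$-averages are stationary and horizontal. We write them as $\bar w^\pm(y)e_1$, where
\begin{equation}\label{eq:means}
\bar w^\pm=m^\pm\mp\tfrac12b_0'\bar\sigma,\qquad \bar\sigma=\bar\psi^{in}/b_0 .
\end{equation}

\begin{proposition}\label{prop:scat}
Let $b_0$ satisfy \eqref{eq:H}. On each mode $k\neq0$, the generator of \eqref{eq:linh} has purely absolutely continuous spectrum. For each datum in $\XX$ there are $F^\pm\in L^2(\T^2)$, with zero $x$-average, such that \eqref{eq:scat} holds and
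\begin{equation}\label{eq:scath}
\lim_{t\to\infty}\big\|w^\pm(t)-\big(\bar w^\pm+F^\pm(x\pm b_0t,y)\big)e_1\big\|=0 .
\end{equation}
The map $(u^{in},a^{in})_{\neq}\mapsto(F^+,F^-)$ is a linear isomorphism onto all real pairs in $L^2$ with zero $x$-average.
\end{proposition}

We use two classical results on bounded self-adjoint operators.
\begin{itemize}
\item \emph{Mourre's theorem} \cite{Mou81}. Let $A$ be self-adjoint, and suppose that $t\mapsto\e^{itA}L\e^{-itA}$ is twice norm differentiable. Suppose that $1_I(L)\,i[L,A]\,1_I(L)\geq c\,1_I(L)+\mathcal K$ for an open interval $I$, with $c>0$ and $\mathcal K$ compact. Then $L$ has no singular continuous spectrum in $I$.
\item \emph{Pearson's theorem} \cite{Pea78}. If $\mathcal I$ is bounded and $\mathcal IH-H_0\mathcal I$ is trace class, then $\e^{-itH_0}\mathcal I\e^{itH}$ converges strongly as $t\to\infty$ on the absolutely continuous subspace of $H$.
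\end{itemize}

\subsection{The spectrum}
Fix $k\neq0$ and replace $\de_x$ by $ik$. Let $\HH_k$ be the space of pairs $(u,h)\in L^2(\T)$ satisfying the constraints in \eqref{eq:linh}. On this space, \eqref{eq:linh} has generator $iH$, where
\[
H(u,h)=k(\mathcal T^*h,\mathcal Tu),\qquad \mathcal Tu=b_0u .
\]
The map $\mathcal T$ is invertible between the two constraint spaces. By polar decomposition, $H$ is unitarily equivalent to $k|\mathcal T|\oplus(-k|\mathcal T|)$. In terms of the stream function of $u$, the operator $\mathcal T^*\mathcal T$ is unitarily equivalent to
\[
L=\Lambda^{-1}\big(-\de_yb_0^2\de_y+k^2b_0^2\big)\Lambda^{-1}\quad\text{on }L^2(\T),\qquad \Lambda=(k^2-\de_{yy})^{1/2}.
\]
It suffices to show that $L$ is absolutely continuous.

The operator $L$ is pseudodifferential of order zero, with principal symbol $b_0^2$. Let $A=\frac i2(b_0'\de_y+\de_yb_0')$. All iterated commutators of $L$ with $A$ have order zero. Both $L-b_0^2$ and $i[L,A]-2b_0(b_0')^2$ are compact.

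Let $I$ be a bounded interval whose closure contains no critical value of $b_0^2$. Choose a continuous function $\chi$ that equals $1$ on $I$ and vanishes near those values. Since $\chi(L)-\chi(b_0^2)$ is compact,
\[
\chi(L)\,i[L,A]\,\chi(L)\geq c\,\chi(L)^2+\text{compact}.
\]
There are finitely many critical values, so Mourre's theorem excludes singular continuous spectrum.

Suppose now that $Lf=\zeta f$. Then $\phi=\Lambda^{-1}f\in H^1$ satisfies
\[
\big((b_0^2-\zeta)\phi'\big)'=k^2(b_0^2-\zeta)\phi .
\]
The function $(b_0^2-\zeta)\phi'$ is continuous. It vanishes wherever $b_0^2=\zeta$, since otherwise $\phi'\notin L^2$. There are finitely many such points. Integrating by parts between consecutive ones, or over $\T$ if there are none, gives $\int(b_0^2-\zeta)(|\phi'|^2+k^2|\phi|^2)=0$. The integrand has a fixed sign, so $\phi=0$. Thus $L$ has no eigenvalues.

\subsection{Proof of Proposition \ref{prop:scat}}
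Set $\mathcal I(u,h)=(w^+,w^-)$ and $H_0=\operatorname{diag}(kb_0,-kb_0)$. By \eqref{eq:linh},
\[
(\de_t\mp ikb_0)w^\pm=-\tfrac12\nabla\Pi,\qquad \Delta\Pi=2ikb_0'h_2=2k^2b_0b_0'\sigma .
\]
Since $\|\sigma\|_{H^1}\lesssim\|h\|$, the map $(u,h)\mapsto\nabla\Pi$ is bounded from $\HH_k$ into $H^2(\T)$. Hence $\mathcal IH-H_0\mathcal I$ is trace class, and Pearson's theorem shows that $\e^{\mp ikb_0t}w^\pm(t)$ converges in $L^2$.

The solution tends weakly to zero, by the Riemann--Lebesgue lemma. The components $u_2,h_2$ and $\sigma$ are bounded in $H^1(\T)$, so they tend to zero strongly. The limits therefore have the form $F_k^\pm e_1$, and $\|F_k^+\|^2+\|F_k^-\|^2$ equals the conserved energy of the mode. Summing over $k$ by dominated convergence gives \eqref{eq:scath} and \eqref{eq:scat}.

For surjectivity, let $F=(F_k^+e_1,F_k^-e_1)$ be arbitrary. The operator $H_0$ is absolutely continuous, so $z=2\lim\e^{-itH}\mathcal I^*\e^{itH_0}F$ exists. Here $2\mathcal I\mathcal I^*$ is the orthogonal projection onto the range of $\mathcal I$. A field $fe_1$ lies within $C_k\|f\|_{H^{-1}}$ of the divergence-free fields, and $\e^{itH_0}F$ tends weakly to zero. Applying this observation to the $u$ component, and to the $h$ component divided by $b_0$, we see that the distance from $\e^{itH_0}F$ to the range of $\mathcal I$ tends to zero. Thus $\mathcal I\e^{itH}z-\e^{itH_0}F\to0$, and the proof is complete.

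\section{Test functions carried by the field lines}\label{sec:test}
In this section and the next, we fix $\tau_*\geq1$ and assume that the data are bounded in $\XX$, that $\ell$ is small, and that
\[
\eps\lesssim\ell,\qquad 1\leq t\leq T:=\tau_*/\ell .
\]
Put $z=(u,h)$, and define
\[
d(t)=1+\|\nabla z(t)\|,\qquad \ee(t)=t^{-2}+\ell^2+\ell^4d(t)^2 .
\]
By \eqref{eq:apriori}, the Cauchy--Schwarz inequality and the Gagliardo--Nirenberg inequality,
\begin{equation}\label{eq:d}
\|z\|\lesssim1,\qquad \|z\|_{L^3}^3+\|z\|_{L^4}^2\lesssim d,\qquad \int_0^Td\,\dd t\leq C_*\ell^{-2},\qquad \int_{T_0}^T\ee\,\dd t\lesssim\frac1{T_0}+\ell
\end{equation}
for $1\leq T_0\leq T$. The letter $C_*$ is reserved for constants depending only on $b_0,\PP,\tau_*$ and the bound on the data. Other constants may also depend on the profiles introduced below and on the bound for $\eps/\ell$. Each of the quantities
\[
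\ell/t,\qquad \eps/t,\qquad \eps\ell,\qquad \mu t,\qquad \mu d,\qquad \eps\mu d^2,\qquad \eps^2d/t
\]
is $O(\ee)$, and we use this without further comment.

A \emph{profile} is a real finite sum
\[
f(\tau,x,\theta,s)=\sum_{k,n}f_{kn}(\tau,s)\e^{i(kx+n\theta)},\qquad f_{kn}\in C^\infty([0,\tau_*]\times\T),
\]
such that, for $n\neq0$, the coefficient $f_{kn}$ vanishes for $s$ near the zeros of $b_0'$. Products of profiles are profiles. We set
\[
[f](t,x,s)=f(\ell t,x,b_0(s)t,s),\qquad \DD=\tau b_0'(s)\de_\theta,
\]
so that
\begin{equation}\label{eq:prof}
[f]_t=[b_0\de_\theta f+\ell\de_\tau f],\qquad [f]_s=\ell^{-1}[\DD f]+[\de_sf].
\end{equation}
Subscripts $t,x,s$ denote partial derivatives in the variables $(t,x,s)$. Inside integrals over $\T^2$, such functions are evaluated at $s=s(t,x,y)$.

For every profile $f$,
\begin{equation}\label{eq:avg}
\int_{\T^2}[f]\,\dd x\,\dd y=2\pi\int_\T f_{00}(\ell t,s)\,\dd s+O(\eps+1/t).
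\end{equation}
Indeed, inserting the factor $\de_ys=1+\eps h_1/\beta$ costs $O(\eps)$ and turns $\dd y$ into $\dd s$. This step needs only $s(y+2\pi)=s(y)+2\pi$, and not monotonicity. One integration by parts in $s$ then bounds the terms with $n\neq0$.

\begin{proposition}\label{prop:test}
Let $p^\pm$ be profiles whose $\theta$-averages $\bar p^\pm$ depend only on $s$ and satisfy $\int(\bar p^++\bar p^-)\,\dd s=0$. Put $\mathcal V=p^++p^-$ and $\mathcal G=p^+-p^-$. There is a function
\begin{equation}\label{eq:Q}
Q(t)=2\sum_\pm\l w_1^\pm,[p^\pm]\r+O(\eps+1/t)
\end{equation}
such that
\begin{equation}\label{eq:dQ}
\begin{aligned}
\ddt Q={}&2\sum_\pm\big\l w_1^\pm,\big[b_0(\de_\theta\mp\de_x)p^\pm+\ell\de_\tau p^\pm\big]\big\r+\eps\NN\\
&-\frac\nu\ell\l\omega,[\DD\mathcal V]\r-\frac\eta\ell\l j,[\DD\mathcal G]\r+{\rm Err},
\end{aligned}
\end{equation}
where
\begin{gather}
\NN=\l u\cdot h,[\de_\theta\mathcal V]\r+\tfrac12\big\l u_1^2-u_2^2-3h_1^2-h_2^2,[\de_x\mathcal V]\big\r,\label{eq:N}\\
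|{\rm Err}|\leq C_*\eps^2\|\de_x\mathcal V\|_{L^\infty}\|z\|_{L^3}^3+O(\ee)+O(1/t).\label{eq:Err}
\end{gather}
The last term in \eqref{eq:Err} is absent if $\de_\theta p^\pm=\pm\de_xp^\pm$.
\end{proposition}

The point is that $\NN$ contains no derivative in $s$, and is therefore bounded uniformly in time.

\subsection{Two balances}
Let $q^\pm$ be the profile with zero $\theta$-average that solves $b_0'\de_\theta q^\pm=p^\pm-\bar p^\pm$. Define
\[
\Phi^\pm=\int_0^s\bar p^\pm+\frac1t[q^\pm],\qquad P^\pm=\Phi^\pm_s=[p^\pm]+\frac1t[\de_sq^\pm].
\]
By \eqref{eq:prof}, uniformly in $(x,s)$,
\begin{equation}\label{eq:bounds}
P^\pm,P_t^\pm,P_x^\pm=O(1),\qquad \Phi_x^\pm,\Phi_{xx}^\pm=O(1/t),\qquad P_s^\pm=\ell^{-1}[\DD p^\pm]+O(1).
\end{equation}
The function $\Phi=\Phi^++\Phi^-$ is periodic in $s$. We set
\[
V=\Phi_s,\qquad g=(P^+-P^-)e_1-(\Phi^+-\Phi^-)_x\,e_2,\qquad Q=\l u,\nabla^\perp\Phi\r+\l h,g\r .
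\]
By \eqref{eq:geom} and \eqref{eq:s}, any function $G(t,x,s)$ obeys the chain rules
\begin{equation}\label{eq:chain}
\begin{gathered}
\nabla^\perp G=G_s\Big(e_1+\frac{\eps h}{\beta}\Big)-G_xe_2,\qquad B\cdot\nabla G=(\beta+\eps h_1)G_x,\\
D_tG=G_t+\eps u_1G_x+\eps\eta\frac j\beta G_s .
\end{gathered}
\end{equation}
The first of these and \eqref{eq:bounds} give \eqref{eq:Q}. Since $\l u,\nabla^\perp\Phi\r=-\l\omega,\Phi\r$, the vorticity equation in \eqref{eq:u} yields
\begin{equation}\label{eq:balu}
\ddt\l u,\nabla^\perp\Phi\r=-\l\omega,\Phi_t\r+\l j,\beta\Phi_x\r-\eps\l\omega u_1-jh_1,\Phi_x\r-\eps\eta\l\omega j,V/\beta\r-\nu\l\omega,\Delta\Phi\r .
\end{equation}
In the same way, \eqref{eq:h} gives
\begin{equation}\label{eq:balh}
\begin{aligned}
\ddt\l h,g\r={}&\l h,g_t\r-\l u,\beta g_x\r+\eps\l u_1h_2-u_2h_1,g_{2,x}\r+\eps\eta\l jh,g_s/\beta\r\\
&-\eta\l j,\curl g+\beta'g_1/\beta\r+\eta\l\beta''h/\beta,g\r .
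\end{aligned}
\end{equation}

\subsection{Error estimates and proof of Proposition \ref{prop:test}}
We integrate by parts in the first two terms of \eqref{eq:balu} and use \eqref{eq:chain}:
\begin{align*}
-\l\omega,\Phi_t\r&=\l u_1,V_t\r-\l u_2,\Phi_{xt}\r+\eps\l u\cdot h,V_t/\beta\r,\\
\l j,\beta\Phi_x\r&=-\l h_1,\beta V_x\r+\l h_2,\beta\Phi_{xx}\r-\eps\l|h|^2,V_x\r+O(\eps/t).
\end{align*}
For the third term, the conditions on $\dv u$ and $\dv h$ give
\[
\omega u_1-jh_1=\tfrac12\de_y(u_1^2-u_2^2-h_1^2+h_2^2)-\de_x(u_1u_2-h_1h_2)-\frac{\beta'}{\beta}|h|^2 .
\]
The derivatives of $\Phi_x(t,x,s(t,x,y))$ in $y$ and $x$ are $V_x(1+\eps h_1/\beta)$ and $\Phi_{xx}-\eps V_xh_2/\beta$. Hence
\[
\Big|-\eps\l\omega u_1-jh_1,\Phi_x\r-\frac\eps2\l u_1^2-u_2^2-h_1^2+h_2^2,V_x\r\Big|\leq C_*\eps^2\|V_x\|_{L^\infty}\|z\|_{L^3}^3+O(\eps/t).
\]
Since $V_x=[\de_x\mathcal V]+O(1/t)$, this error is allowed by \eqref{eq:Err}. The fourth term in \eqref{eq:balu} is $O(\eps\mu d^2)$.

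For the viscous term we expand
\[
\Delta\Phi=V_s|\nabla s|^2+V\Delta s+2V_x\de_xs+\Phi_{xx}.
\]
Here $|\nabla s|^2=1+O(\eps|h|+\eps^2|h|^2)$ and $\Delta s=\eps\curl(h/\beta)=O(\eps|\nabla h|+\eps|h|+\eps^2|h|^2)$. Also $\eps V_s=O(1)$. By \eqref{eq:d}, $\|\Delta\Phi-V_s\|\lesssim1+\eps d$, and so
\[
-\nu\l\omega,\Delta\Phi\r=-\frac\nu\ell\l\omega,[\DD\mathcal V]\r+O(\mu d+\eps\mu d^2).
\]

In \eqref{eq:balh}, the third term is $O(\eps/t)$ and the fourth is $O(\mu d)$. By \eqref{eq:bounds} and \eqref{eq:chain} we have $\|\curl g-\ell^{-1}[\DD\mathcal G]\|\lesssim1$. The second line of \eqref{eq:balh} is therefore $-\eta\ell^{-1}\l j,[\DD\mathcal G]\r+O(\mu d)$.

We now collect the terms. Note that $\beta=b_0(s)+O(\mu t)$, and hence $V_t/\beta=[\de_\theta\mathcal V]+O(\ell+1/t)$. Thus the quadratic terms add up to $\eps\NN+O(\ee)$. With $L_\pm G=G_t\mp\beta G_x$, the remaining linear terms add up to
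\[
2\sum_\pm\big(\l w_1^\pm,L_\pm P^\pm\r-\l w_2^\pm,L_\pm\Phi^\pm_x\r\big).
\]
Finally, \eqref{eq:prof} gives
\begin{align*}
L_\pm P^\pm&=\big[b_0(\de_\theta\mp\de_x)p^\pm+\ell\de_\tau p^\pm\big]+t^{-1}\big[b_0(\de_\theta\mp\de_x)\de_sq^\pm\big]+O(\ee),\\
L_\pm\Phi_x^\pm&=t^{-1}\big[b_0(\de_\theta\mp\de_x)\de_xq^\pm\big]+O(\ee).
\end{align*}
If $\de_\theta p^\pm=\pm\de_xp^\pm$, then $q^\pm$ satisfies the same relation and both terms of order $1/t$ vanish. This proves Proposition \ref{prop:test}.

\section{The relative energy}
Suppose now that $\ell\to0$ and $\eps/\ell\to\lambda$. Let $\bar p^\pm\in C^\infty(\T)$ satisfy $\int(\bar p^++\bar p^-)=0$. Let $G^\pm(x,s)$ be real trigonometric polynomials in $x$ with zero mean, whose coefficients $G_k^\pm$ are smooth and vanish near the zeros of $b_0'$. Define
\begin{equation}\label{eq:p}
p^\pm=\bar p^\pm(s)+\sum_{k\neq0}G_k^\pm(s)\exp\Big\{ik\big(x\pm\theta-2\lambda\tau\bar p^\mp(s)\big)-\tfrac13k^2b_0'(s)^2\tau^3\Big\}.
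\end{equation}
These profiles satisfy
\begin{equation}\label{eq:peq}
\de_\theta p^\pm=\pm\de_xp^\pm,\qquad \de_\tau p^\pm=\DD^2p^\pm-2\lambda\bar p^\mp\de_xp^\pm .
\end{equation}
For fixed $(\tau,\theta,s)$, the sum in \eqref{eq:p} is obtained from $G^\pm$ by a translation and a heat flow in $x$. Hence
\[
\|\de_xp^\pm\|_{L^\infty}\leq M:=\max_\pm\|\de_xG^\pm\|_{L^\infty}.
\]
We measure the distance from the solution by
\[
r^\pm=w^\pm-[p^\pm]e_1,\qquad \RR=\|r^+\|^2+\|r^-\|^2 .
\]

\begin{proposition}\label{prop:rel}
There is a constant $C_p$, depending on the profiles, such that for every fixed $T_0\geq1$,
\[
\limsup\ \sup_{T_0\leq t\leq T}\RR(t)\leq\e^{C_*M(\lambda+\lambda^2)}\Big(\limsup\RR(T_0)+\frac{C_p}{T_0}\Big).
\]
\end{proposition}

\subsection{Non-resonant terms}
We call a profile $f$ \emph{non-resonant for the sign $\pm$} if $f_{kn}=0$ whenever $n=0$ or $n=\pm k$.

\begin{lemma}\label{lem:nonres}
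For such a profile, and for $1\leq T_0\leq t\leq T$,
\[
\Big|\int_{T_0}^t\l r_1^\pm,[f]\r\,\dd t'\Big|\lesssim\log(1/\ell).
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:test} to an auxiliary pair of profiles. The one with sign $\pm$ has coefficients $f_{kn}/(ib_0(n\mp k))$, and the other is zero. The corresponding $Q$ is bounded, and
\[
\ddt Q=2\l w_1^\pm,[f]\r+O(\ell+\ell^2d+\ee+1/t).
\]
By \eqref{eq:d}, the integral of $\l w_1^\pm,[f]\r$ is $O(\log(1/\ell))$. The profile $p^\pm$ in \eqref{eq:p} contains only modes with $n=\pm k$, so $(p^\pm f)_{00}=0$. By \eqref{eq:avg}, $\l[p^\pm],[f]\r=O(\eps+1/t)$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rel}}
Let $Q$ be associated with the profiles \eqref{eq:p}, and put
\[
S(\tau)=2\pi\int_\T\big((p^+)^2+(p^-)^2\big)_{00}\,\dd s .
\]
By \eqref{eq:Q} and \eqref{eq:avg},
\begin{equation}\label{eq:RQ}
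\RR=\EE-Q+S(\ell t)+O(\eps+1/t).
\end{equation}
Moreover, \eqref{eq:avg} gives $\ell S'(\ell t)=2\ell\sum_\pm\l[p^\pm],[\de_\tau p^\pm]\r+O(\ee)$. Set $X=\ell^{-1}[\DD\mathcal V]$ and $Y=\ell^{-1}[\DD\mathcal G]$. Then \eqref{eq:energy} and \eqref{eq:dQ} yield
\begin{equation}\label{eq:rel1}
\begin{aligned}
\ddt\big(\EE-Q+S(\ell t)\big)\leq{}&\nu\big(\l\omega,X\r-\|\omega\|^2\big)+\eta\big(\l j,Y\r-\|j\|^2\big)-2\ell\sum_\pm\l r_1^\pm,[\de_\tau p^\pm]\r\\
&-\eps\NN+C_*M\eps^2\|z\|_{L^3}^3+O(\ee).
\end{aligned}
\end{equation}
We estimate the dissipative, quadratic and cubic terms in turn.

\emph{Dissipative terms.} We have $\l\omega,X\r-\|\omega\|^2\leq\|X\|^2-\l\omega,X\r$. By \eqref{eq:prof} and \eqref{eq:chain},
\[
-\l\omega,X\r=\l u,\nabla^\perp X\r=\ell^{-2}\l u_1,[\DD^2\mathcal V]\r+O(1/\ell).
\]
The same computation gives $-\l j,Y\r=\ell^{-2}\l h_1,[\DD^2\mathcal G]\r+O(1/\ell)$. Now substitute
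\[
u_1=[\mathcal V]+r_1^++r_1^-,\qquad h_1=[\mathcal G]+r_1^+-r_1^-,\qquad \nu=\ell^3(1+\kappa),\qquad \eta=\ell^3(1-\kappa).
\]
The profile $(\DD\mathcal V)^2+\mathcal V\DD^2\mathcal V$ is a $\theta$-derivative, and so is its analogue for $\mathcal G$. By \eqref{eq:avg}, they contribute $O(\ee)$. The first two terms on the right of \eqref{eq:rel1} are therefore at most
\begin{equation}\label{eq:diss}
2\ell\sum_\pm\big\l r_1^\pm,[\DD^2p^\pm+\kappa\DD^2p^\mp]\big\r+O(\ee).
\end{equation}

\emph{Quadratic terms.} Since $\de_\theta\mathcal V=\de_x\mathcal G$, formula \eqref{eq:N} becomes
\[
\NN=\sum_\pm\big\l4w_1^+w_1^--2|w^\mp|^2,[\de_xp^\pm]\big\r .
\]
We expand this in powers of $r^\pm$. The part that is quadratic in $r^\pm$ is bounded by $C_*M\RR$. The part without $r^\pm$ is the integral of
\[
\sum_\pm\big[\,2p^\mp\de_x(p^\pm)^2-2(p^\mp)^2\de_xp^\pm\big].
\]
Each summand is a function of $x\mp\theta$ times the derivative of a function of $x\pm\theta$. It thus has zero average in $(x,\theta)$, and its integral is $O(\eps+1/t)$ by \eqref{eq:avg}. The part that is linear in $r^\pm$ equals
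\[
4\sum_\pm\big\l r_1^\pm,[\,p^\mp\de_xp^\pm-p^\pm\de_xp^\mp+p^\mp\de_xp^\mp]\big\r=4\sum_\pm\big\l r_1^\pm,[\,\bar p^\mp\de_xp^\pm+f^\pm]\big\r,
\]
where
\[
f^\pm=\pm\de_\theta\big(p^\pm(p^\mp-\bar p^\mp)\big)+p^\mp\de_xp^\mp .
\]

The profile $f^\pm$ is non-resonant for the sign $\pm$. To see this, take the upper sign. The modes of the first term are $(k,n)=(k_1+k_2,k_1-k_2)$ with $k_2\neq0$, so $n\neq k$, and the derivative $\de_\theta$ removes those with $n=0$. The second term has only modes with $n=-k\neq0$. The same is true of $\DD^2p^-$, which is therefore non-resonant as well. The lower sign is symmetric.

\emph{Cubic term.} Choose a constant $C$, depending on the profiles, such that $\zeta:=(|z|-C)_+\leq2(|r^+|+|r^-|)$. Then $|\nabla\zeta|\leq|\nabla z|$, and the inequality $\|\zeta\|_{L^3}^3\lesssim\|\zeta\|^2\|\zeta\|_{H^1}$ gives
\[
\|z\|_{L^3}^3\leq C_*d\,\RR+O(1).
\]

We insert these three estimates into \eqref{eq:rel1}. By \eqref{eq:peq}, the resonant terms cancel up to $O(|\eps-\lambda\ell|)$. What remains is
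\[
\ddt\big(\EE-Q+S(\ell t)\big)\leq\sum_\pm\big\l r_1^\pm,[\,2\ell\kappa\DD^2p^\mp-4\eps f^\pm]\big\r+C_*M(\eps+\eps^2d)\RR+O\big(\ee+|\eps-\lambda\ell|\big).
\]
Integrating, and using \eqref{eq:d}, \eqref{eq:RQ} and Lemma \ref{lem:nonres}, we find
\[
\RR(t)\leq\RR(T_0)+C_p\Big(\frac1{T_0}+\ell\log\frac1\ell+\Big|\frac\eps\ell-\lambda\Big|\Big)+C_*M\int_{T_0}^t(\eps+\eps^2d)\RR\,\dd t' .
\]
By \eqref{eq:d}, $\int_0^T(\eps+\eps^2d)\,\dd t\leq C_*(\eps/\ell+\eps^2/\ell^2)$. Gronwall's lemma concludes the proof.

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\tau_*>\tau+1$ and $\delta>0$. Choose $\bar p^\pm$ and $G^\pm$ as in \eqref{eq:p}, within distance $\delta$ in $L^2$ of $\bar w^\pm$ and $F^\pm$. The constraint on $\bar p^\pm$ can be met because $\int\bar u_1=0$. We construct $G^\pm$ by Fej\'er summation in $x$, followed by a cutoff and a mollification in $y$. These operations do not increase $\|\de_xF^\pm\|_{L^\infty}$. The exponential in Proposition \ref{prop:rel} is therefore bounded independently of $\delta$, both for $\lambda>0$ and for $\lambda=0$.

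For fixed $T_0$, we have $s\to y$ in $L^2$ at time $T_0$, so that
\[
[p^\pm](T_0)\to\bar p^\pm+G^\pm(x\pm b_0T_0,y)\qquad\text{in }L^2 .
\]
Lemma \ref{lem:short} and \eqref{eq:scath} then give $\limsup_{T_0\to\infty}\limsup\RR(T_0)\lesssim\delta^2$. The times $t$ in the statement eventually lie in $[T_0,T]$. Letting $T_0\to\infty$ in Proposition \ref{prop:rel}, we obtain
\begin{equation}\label{eq:close}
\limsup\|w^\pm(t)-[p^\pm](t)e_1\|\leq C\delta,
\end{equation}
with $C$ independent of $\delta$.

It remains to return to the variable $y$. Let $\zeta(x,y)$ be a trigonometric polynomial. Replacing $\zeta(x,y)$ by $\zeta(x,s)$ costs $O(\eps)$, so \eqref{eq:avg} gives $\l[p^\pm],\zeta\r\to\l\bar p^\pm,\zeta\r$. Since $\delta$ is arbitrary, \eqref{eq:close} shows that
\[
h(t)\rightharpoonup(\bar w^+-\bar w^-)e_1=b_0\nabla^\perp\bar\sigma .
\]
The functions $\psi(t)$ are precompact in $L^2$, and $b(t)\to b_0$. By \eqref{eq:limah}, any limit point $\sigma_*$ of $\sigma(t)$ satisfies $\nabla\sigma_*=\nabla\bar\sigma$ and $\int b_0\sigma_*=0=\int b_0\bar\sigma$. Hence, in $L^2$,
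\begin{equation}\label{eq:sig}
\sigma(t)\to\bar\sigma,\qquad (a-h)(t)\to b_0'\bar\sigma e_1,\qquad \big(b_0(s)-b_0(y)\big)t\to\lambda\tau b_0'\bar\sigma .
\end{equation}
The profiles are Lipschitz, so $[p^\pm](t)$ differs by $o(1)$ in $L^2$ from
\[
\bar p^\pm(y)+\sum_{k\neq0}G_k^\pm(y)\exp\Big\{ik\big(x\pm b_0t\pm\lambda\tau b_0'\bar\sigma-2\lambda\tau\bar p^\mp\big)-\tfrac13k^2(b_0')^2\tau^3\Big\}.
\]
As $\delta\to0$, this expression converges in $L^2$, uniformly in $t$, to the same one with $(\bar w^\pm,F^\pm)$ in place of $(\bar p^\pm,G^\pm)$. By \eqref{eq:means},
\[
\pm b_0'\bar\sigma-2\bar w^\mp=-2m^\mp,\qquad \bar w^\pm\pm\tfrac12b_0'\bar\sigma=m^\pm .
\]
Finally, $(u\pm a)/2=w^\pm\pm(a-h)/2$ and $(\nu+\eta)t^3/6\to\tau^3/3$. Together with \eqref{eq:close} and \eqref{eq:sig}, this proves \eqref{eq:main}. Parseval's identity then gives \eqref{eq:law}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:thr}]
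By Proposition \ref{prop:energy}, there is $C_0$ such that $\|(u,a)(t)\|\leq C_0\|(u,a)(t_0)\|$ for $t\geq t_0$. The data with zero $x$-average in the unit ball of $H^\alpha$ form a compact subset of $\XX$. The right-hand side of \eqref{eq:law} is continuous on this set, and it decreases to zero as $\tau\to\infty$ because $b_0'\neq0$ almost everywhere. By Dini's theorem, there is $K>0$ such that it is at most $(\delta/2C_0)^2$ at $\tau=K$, for all such data.

If no suitable $c$ existed, there would be a sequence of counterexamples with $\mu\to0$, $\eps/\ell\to0$ and convergent normalized data. For these data $m^\pm=0$. Theorem \ref{thm:main} gives $\limsup\|(u,a)(K/\ell)\|\leq\delta/2C_0$. Hence $\|(u,a)(t)\|\leq\delta$ for all $t\geq K/\ell$ far enough along the sequence, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Take any sequence with $\eps,\mu\to0$ and data of norm at most one. We may assume that $\eta/\mu\to\vartheta>0$, and we must show that the time average tends to zero.

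Let $S_N$ be the projection onto the Fourier modes of $\T^2$ with $k\neq0$ and frequency at most $N$. Put $\gamma(t)=\|S_N(u,a)(t)\|^2$. By Proposition \ref{prop:energy}, for any fixed $L>0$,
\begin{equation}\label{eq:split}
\mu\int_0^{1/\mu}\|(u,a)_{\neq}\|^2\dd t\leq\int_0^1\Big(\frac1L\int_0^L\gamma(\rho/\mu+t)\,\dd t\Big)\dd\rho+O(\mu L)+O(N^{-2}).
\end{equation}

Fix $\rho>0$. The profile $\e^{\vartheta\rho\de_{yy}}b_0$ is positive, analytic and non-constant, so it satisfies \eqref{eq:H}. By Lemma \ref{lem:short}, every limit point of the inner average in \eqref{eq:split} is the corresponding average for a linear solution with this profile and with bounded energy. That average is a finite sum of terms
\[
\frac1L\int_0^L|\l\e^{itH}z,\zeta\r|^2\dd t\leq\|z\|^2\Big(\frac1{L^2}\int_0^L\!\!\int_0^L|\l\e^{i(t-t')H}\zeta,\zeta\r|^2\dd t\,\dd t'\Big)^{1/2},
\]
where $\zeta\in\HH_k$, $k\neq0$, does not depend on $z$. The inequality bounds an operator norm by a Hilbert--Schmidt norm. Its right-hand side tends to zero as $L\to\infty$, because $H$ is absolutely continuous by Proposition \ref{prop:scat}.

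The inner averages are uniformly bounded. We may therefore take the upper limit in \eqref{eq:split} by Fatou's lemma, and then let $L\to\infty$ by dominated convergence. The result is $O(N^{-2})$. Since $N$ is arbitrary, the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCZ17} J. Bedrossian and M. Coti Zelati, \emph{Enhanced dissipation, hypoellipticity, and anomalous small noise inviscid limits in shear flows}, Arch. Ration. Mech. Anal. 224 (2017).

\bibitem{CHZ26} Y. Cai, B. Han and N. Zhao, \emph{Global nonlinear stability of the 2D incompressible viscous non-resistive MHD under sheared magnetic field}, arXiv:2606.29160.

\bibitem{CKRZ08} P. Constantin, A. Kiselev, L. Ryzhik and A. Zlato\v{s}, \emph{Diffusion and mixing in fluid flow}, Ann. of Math. 168 (2008).

\bibitem{CZ20} M. Coti Zelati, \emph{Stable mixing estimates in the infinite P\'eclet number limit}, J. Funct. Anal. 279 (2020).

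\bibitem{Daf79} C. M. Dafermos, \emph{The second law of thermodynamics and stability}, Arch. Ration. Mech. Anal. 70 (1979).

\bibitem{Dolce} M. Dolce, \emph{Stability threshold of the 2D Couette flow in a homogeneous magnetic field using symmetric variables}, arXiv:2308.12589.

\bibitem{GNRS20} E. Grenier, T. T. Nguyen, F. Rousset and A. Soffer, \emph{Linear inviscid damping and enhanced viscous dissipation of shear flows by using the conjugate operator method}, J. Funct. Anal. 278 (2020).

\bibitem{HP83} J. Heyvaerts and E. R. Priest, \emph{Coronal heating by phase-mixed shear Alfv\'en waves}, Astron. Astrophys. 117 (1983).

\bibitem{HMRW85} D. D. Holm, J. E. Marsden, T. Ratiu and A. Weinstein, \emph{Nonlinear stability of fluid and plasma equilibria}, Phys. Rep. 123 (1985).

\bibitem{LX19} Z. Lin and M. Xu, \emph{Metastability of Kolmogorov flows and inviscid damping of shear flows}, Arch. Ration. Mech. Anal. 231 (2019).

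\bibitem{LXY19} C.-J. Liu, F. Xie and T. Yang, \emph{MHD boundary layers theory in Sobolev spaces without monotonicity I: Well-posedness theory}, Comm. Pure Appl. Math. 72 (2019).

\bibitem{LMZZ22} H. Liu, N. Masmoudi, C. Zhai and W. Zhao, \emph{Linear damping and depletion in flowing plasma with strong sheared magnetic fields}, arXiv:2103.14614.

\bibitem{MZ22} N. Masmoudi and W. Zhao, \emph{Stability threshold of two-dimensional Couette flow in Sobolev spaces}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 39 (2022).

\bibitem{MZ26} N. Masmoudi and W. Zhao, \emph{Enhanced dissipation of the sheared magnetic field for the two-dimensional MHD equations}, arXiv:2612.10426.

\bibitem{Mou81} E. Mourre, \emph{Absence of singular continuous spectrum for certain self-adjoint operators}, Comm. Math. Phys. 78 (1981).

\bibitem{Pea78} D. B. Pearson, \emph{A generalization of the Birman trace theorem}, J. Funct. Anal. 28 (1978).

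\bibitem{RZ17} S. Ren and W. Zhao, \emph{Linear damping of Alfv\'en waves by phase mixing}, SIAM J. Math. Anal. 49 (2017).

\bibitem{Sch94} S. Schochet, \emph{Fast singular limits of hyperbolic PDEs}, J. Differential Equations 114 (1994).

\bibitem{ST83} M. Sermange and R. Temam, \emph{Some mathematical questions related to the MHD equations}, Comm. Pure Appl. Math. 36 (1983).

\bibitem{WZ24} F. Wang and Z. Zhang, \emph{The stability threshold for 2D MHD equations around Couette with general viscosity and magnetic resistivity}, arXiv:2410.20404.

\end{thebibliography}

\end{document}
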